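\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Sparse PCA: Recovery Below the BBP Transition up to Sparsity $n^{5/6}$}
\author{Claude}
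\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$ Gaussian samples in dimension $p\asymp n$ with covariance $I_p+(\lambda-1)vv^\top$, where the unit vector $v$ has $m$ non-zero entries of equal magnitude. Principal component analysis (PCA) is informative only above the Baik--Ben Arous--P\'ech\'e (BBP) transition $\lambda_c=1+\sqrt{p/n}$. Known polynomial-time guarantees below $\lambda_c$ require $m\lesssim\sqrt n$, and this is commonly regarded as the limit.

We show that the sparsity at which efficient algorithms stop improving on PCA is much larger. For $\sqrt n\lesssim m\le n^{5/6-\delta}$, an algorithm running in time $O(n^3)$ recovers $v$ exactly at signal strength $\lambda_c-c\sqrt n/m$, which is polynomially far outside the $n^{-1/3}$ critical window of PCA. When $m/\sqrt n\to\beta$ is a large constant, this gains order $\beta^{-1}$ over PCA, whereas the best thresholding kernel gains at most order $\beta^{-4}$. The algorithm assembles $v$ from bands of principal components, none of which is individually informative.

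We also prove a matching lower bound against statistics that are low-degree in the sample eigenvectors and arbitrary in the sample eigenvalues. It shows that neither the margin $\sqrt n/m$ nor the exponent $5/6$ can be improved within this class.
\end{abstract}

\section{Introduction}

Sparsity is the structural assumption most often used to repair PCA in high dimensions. The standard setting for measuring its benefit is the spiked covariance model \cite{JL}, in which one observes $n$ independent samples from $\mathcal N(0,\Sigma)$ with
\begin{equation}\label{model}
\Sigma=I_p+(\lambda-1)vv^\top ,
\end{equation}
and wishes to estimate the unit vector $v$. When $p\asymp n$, the leading eigenvector $u_1$ of the sample covariance $Y$ is correlated with $v$ only above the BBP transition $\lambda_c=1+\sqrt{p/n}$ \cite{BBP,Paul}. The transition takes place in a window of width $n^{-1/3}$ \cite{BBP,BV}, and for $\lambda\le\lambda_c$ one has $\ip{u_1,v}^2\le n^{-1/3+o(1)}$ \cite{BKYY}.

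Suppose now that $v$ has $m$ non-zero entries. Exhaustive search recovers $v$ below $\lambda_c$ whenever $m\log p\ll n$, but efficient methods need far more sparsity. Diagonal thresholding requires $m\lesssim\sqrt{n/\log p}$ \cite{JL,AW}, and covariance thresholding requires $m\lesssim\sqrt n$ \cite{KNV,DM}. Feldman, Misiakiewicz, and Romanov \cite{FMR} analyzed the regime $m/\sqrt n\to\beta$. They found the exact phase transition of every thresholding kernel, and showed that the best one lies strictly below $\lambda_c$ and returns to $\lambda_c$ as $\beta\to\infty$. They also recall the central question of the area: is $m\lesssim\sqrt n$ necessary for efficient estimation below the BBP transition?

This work shows that it is not, and determines how far below the transition one can go. The answer is governed by
\begin{equation}\label{tau}
\eps=\lambda_c-\lambda,\qquad \beta=\frac m{\sqrt n},\qquad \tau=\eps\beta .
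\end{equation}
The critical regime is $\tau\asymp1$ rather than $\beta\asymp1$. It extends from $m\asymp\sqrt n$, where $\eps\asymp1$, to $m\asymp n^{5/6}$, where $\eps\asymp n^{-1/3}$ reaches the critical window of PCA.

\subsection{Summary of Contributions}

\begin{enumerate}
\item We introduce an algorithm, the \emph{spectral cascade}, that recovers $v$ exactly in time $O(n^3)$ when $\tau$ is below a small constant and $\beta_0\sqrt n\le m\le n^{5/6-\delta}$ (Theorem \ref{thm:alg}). For example, it succeeds at $m=n^{0.6}$ and $\lambda=\lambda_c-cn^{-0.1}$. The best previous guarantee at these parameters has running time $\exp(\widetilde O(n^{0.2}))$.

\item We prove that polynomials of degree $c\tau^2$ in the eigenvectors of $Y$, with arbitrary dependence on the eigenvalues, cannot distinguish a sparse spike from a uniformly random one when $\tau\to\infty$ and $m\le n^{5/6-\delta}$. For $m\ge n^{5/6+\delta}$, a bound of polynomial degree holds all the way up to $\lambda=\lambda_c$ (Theorem \ref{thm:low}). The two results locate the same boundary (Corollary \ref{cor:phase}).

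\item For fixed $\beta$, we show that no thresholding kernel goes more than $O(\beta^{-4})$ below $\lambda_c$ (Proposition \ref{prop:gct}). The cascade reaches $c/\beta$ at the same order of computational cost.
\end{enumerate}

Two limitations should be kept in mind. First, our margin below $\lambda_c$ vanishes as $\beta\to\infty$. We do not contradict the conjecture that recovery is hard for \emph{fixed} $\lambda<\lambda_c$ and $m\gg\sqrt n$, and our lower bound supports it. Second, the lower bound concerns a class of statistics, not all polynomial-time algorithms.

Section \ref{sec:results} states the results, and Section \ref{sec:edge} gives the two random matrix estimates behind them. The proofs are in Section \ref{sec:proofs} and Appendices \ref{app:A} and \ref{app:B}.

\subsection{Related Work}

Ding, Kunisky, Wein, and Bandeira \cite{DKWB} recover $v$ below $\lambda_c$ in time $\exp(\widetilde O(\beta^2))$, and prove a low-degree lower bound of matching order for fixed $\lambda<\lambda_c$. Novikov \cite{Nov} removes logarithmic losses, so that every fixed $\beta$ is solvable in polynomial time, with an exponent growing like $\beta^2$. Neither guarantee improves as $\lambda$ approaches $\lambda_c$. Reductions from planted clique \cite{BR,BB} give conditional hardness for signal strengths well below $\lambda_c$. Kunisky and Mao \cite{KM} recently improved the polynomial-time algorithms for planted cliques of size $\Theta(\sqrt n)$.

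Our algorithm starts from an observation of Bloemendal, Knowles, Yau, and Yin \cite{BKYY}: near the transition, the principal components close to the spectral edge have a small bias toward $v$. We treat the span of these components as a noisy instance of the planted sparse vector problem. Reweighting by leverage scores is the method of Hopkins, Schramm, Shi, and Steurer \cite{HSSS} for that problem, sharpened by Mao and Wein \cite{MW}. It is a relative of varimax rotation \cite{RZ}. Bandeira, Kunisky, and Wein \cite{BKW} used the link between top eigenspaces and planted vectors in the opposite direction, to derive hardness of certification. Our last step is a truncated power iteration \cite{YZ}. The new element is the use of disjoint spectral bands at increasing scales. Each band supplies fresh randomness, which replaces sample splitting at no cost in signal strength, and the increasing scales amplify a vanishing correlation.

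The lower bound belongs to the low-degree framework \cite{HS,KWB}. Ordinary polynomials are poorly suited to signal strengths near $\lambda_c$, since they need high degree merely to resolve the spectral edge. We therefore give the statistic free access to the eigenvalues. Harmonic decompositions have been used for other invariant problems in \cite{KMW,LM}, and the distinction between eigenvalue and eigenvector tests is studied in \cite{CL}.

\subsection{Model and Notations}

Let $\cV$ be the set of vectors in $\R^p$ with exactly $m$ non-zero entries, each equal to $\pm m^{-1/2}$. Unless stated otherwise, $v\in\cV$ is deterministic, with support $\cS$. Let $Z\in\R^{n\times p}$ have independent standard Gaussian entries, and set
\[
S=n^{-1}Z^\top Z,\qquad Y=\Sigma^{1/2}S\,\Sigma^{1/2},\qquad \theta=\lambda-1,\qquad\gamma=p/n,\qquad\lambda_\pm=(1\pm\sqrt\gamma)^2 .
\]
We assume that $\gamma$ converges to a limit in $(0,\infty)$. The parameters $\lambda$ and $m$ may depend on $n$. We write $Y=U\Lambda U^\top$, where $\Lambda=\diag(\lambda_1\ge\dots\ge\lambda_p)$ and $U$ is uniform among the orthogonal matrices with this property.

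The letters $c$ and $C$ denote positive constants that depend only on $\lim\gamma$ and on a positive lower bound for $\theta$. They may change from line to line, and $\asymp$ hides such constants. ``With high probability'' means with probability $1-o(1)$. The norm $\|\cdot\|$ is Euclidean for vectors and tensors and is the operator norm for matrices. Standard bounds for Gaussian matrices and processes \cite{Ver} are used without further reference.

\subsection{The Spectrum of $Y$ Near Its Upper Edge}

Let $s(z)$ be the Stieltjes transform of the Marchenko--Pastur law:
\begin{equation}\label{mp}
\frac1{s(z)}=-\frac12\Big(z+\gamma-1+\sqrt{z-\lambda_+}\sqrt{z-\lambda_-}\Big),\qquad \frac1{s(\lambda_+)}=-\sqrt\gamma(1+\sqrt\gamma).
\end{equation}
We use two known results. The first is the isotropic local law \cite[Theorem 2.4 and Remark 2.6]{BEKYY}.

\begin{theorem}\label{thm:local}
Fix $\omega\in(0,1/2)$ and a deterministic unit vector $x$. With high probability, for all $z$ with $|z-\lambda_+|\le1/2$ and $\eta=\Im z\ge n^{-1+\omega}$,
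\[
\big|x^\top(S-z)^{-1}x-s(z)\big|\le n^\omega\Big(\sqrt{\frac{\Im s(z)}{n\eta}}+\frac1{n\eta}\Big),\qquad
\big|p^{-1}\mathrm{tr}(S-z)^{-1}-s(z)\big|\le\frac{n^\omega}{n\eta}.
\]
\end{theorem}

The second follows from \cite[Theorem 1.1]{BV} at $\lambda=1$ and $\lambda=\lambda_c$. It extends to intermediate values because the eigenvalues of $Z\Sigma Z^\top$ increase with $\lambda$.

\begin{theorem}\label{thm:edge}
If $1\le\lambda\le\lambda_c$, then $n^{2/3}(\lambda_1-\lambda_+)$ and $n^{2/3}(\lambda_2-\lambda_+)$ are bounded in probability.
\end{theorem}

\section{Results}\label{sec:results}

Section \ref{sec:alg} describes the algorithm and Section \ref{sec:low} the lower bound. Section \ref{sec:cons} combines them and compares the outcome with kernel PCA.

\subsection{The Spectral Cascade}\label{sec:alg}

Define the band of scale $\alpha$ as the interval
\[
I(\alpha)=[\lambda_+-3\alpha^2,\ \lambda_+-\alpha^2].
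\]
Given a constant $c_0>0$, let $\alpha_t=2^tc_0/\beta$, and let $T$ be the smallest $t\ge1$ with $\alpha_t\ge(m/p)^{3/4}$. The bands $I(\alpha_0),\dots,I(\alpha_T)$ are disjoint. Let $Q_t\in\R^{p\times d_t}$ contain the columns of $U$ whose eigenvalues lie in $I(\alpha_t)$. The algorithm has three steps.

\begin{enumerate}
\item \emph{Leverage scores.} Define weights $b_0\in[-1,1]^p$ by
\[
b_{0,i}=\sin\bigg(\frac{p\|Q_0^\top e_i\|^2-d_0}{2\sqrt{d_0}}\bigg).
\]
\item \emph{Cascade.} For $t=1,\dots,T$, let $y_t$ be a leading unit eigenvector of $Q_t^\top\diag(b_{t-1})Q_t$, and set
\[
w_t=Q_ty_t,\qquad b_{t,i}=\phi(\sqrt p\,w_{t,i}),\qquad\text{where }\phi(x)=1-e^{-x^2/2}.
\]
\item \emph{Rounding.} Let $\cJ$ index the $N=\lfloor n/\log^2n\rfloor$ entries of $w_T$ of largest magnitude. Let $x_0$ be a leading unit eigenvector of $Y_{\cJ\cJ}$, extended by zero. Iterate
\[
x_{k+1}=\operatorname*{arg\,max}_{x\in\cV}\ \ip{(Y-I_p)x_k,x}
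\]
$\lceil\log_2n\rceil$ times, and output the last iterate $\widehat v$.
\end{enumerate}
The maximization in Step 3 keeps the signs of the $m$ largest entries. Counting an eigendecomposition of order $d$ as $O(d^3)$ operations, the total cost is $O(n^3)$. The algorithm uses $m$ but not $\lambda$.

\begin{theorem}\label{thm:alg}
There are constants $c_0,\beta_0>0$, depending only on $\lim\gamma$, such that the following holds for every fixed $\delta>0$. If
\[
\beta_0\sqrt n\le m\le n^{5/6-\delta}\qquad\text{and}\qquad|\lambda-\lambda_c|\le c_0\frac{\sqrt n}m,
\]
then for every $v\in\cV$ the spectral cascade returns $\widehat v=\pm v$ with high probability.
\end{theorem}

Both scales in the theorem can be read off from the proof. A band of scale $\alpha\ge|\eps|$ has dimension about $n\alpha^3$, yet it carries a fraction about $\alpha$ of the squared norm of $v$. Such a band can exploit weights whose average on $\cS$ exceeds their overall average by $C\sqrt\alpha$. Leverage scores produce an excess of $1/(\beta\sqrt\alpha)$, which suffices when $\alpha\lesssim1/\beta$. Each later step produces an excess of $\min(1,\alpha n/m)$, which suffices when $\alpha\gg(m/n)^2$. The two requirements are compatible exactly when $m\ll n^{5/6}$.

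\begin{remark}
Any larger known value of $\lambda$ reduces to the theorem. Replacing each sample $x$ by $\sqrt{1-t}\,x+\sqrt t\,g$, with $g$ an independent standard Gaussian vector, multiplies $\theta$ by $1-t$.
\end{remark}

\subsection{A Lower Bound in Terms of Eigenvector Degree}\label{sec:low}

Let $\P$ be the model (\ref{model}) with $v$ uniform on $\cV$. Let $\Q$ be the same model, with the same $\lambda$, and $v$ uniform on the sphere. The eigenvalues have the same law in the two models, so only the eigenvectors can distinguish them.

Recovery is at least as hard as this testing problem when $m\log p=o(n)$. Indeed, with high probability $x^\top Yx=1+\theta\ip{x,v}^2+o(1)$ uniformly over $x\in\cV$, and under $\Q$ we have $\max_{x\in\cV}\ip{x,v}^2=o(1)$. Thus any estimator $\widehat v\in\cV$ whose correlation with $v$ stays bounded away from zero gives a consistent test based on $\widehat v^\top Y\widehat v$.

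A statistic $F(\Lambda,U)$ has \emph{eigenvector degree} at most $k$ if, for each $\Lambda$, it is a polynomial of degree at most $k$ in the entries of $U$. This class contains all polynomials of degree $k/2$ in the entries of any collection of matrix functions of $Y$, such as resolvents and spectral projections. Define
\[
\Adv_k(\Lambda)=\sup_F\ \frac{|\E_\P[F\mid\Lambda]-\E_\Q[F\mid\Lambda]|}{\sqrt{\mathrm{Var}_\Q(F\mid\Lambda)}},
\]
where the supremum is over non-constant statistics of eigenvector degree at most $k$.

\begin{theorem}\label{thm:low}
Fix $\delta>0$. Assume $m\le p/4$ and that $\theta$ is bounded away from zero.
\begin{enumerate}
\item[(a)] If $\eps\ge n^{-1/3+\delta}$ and $k\le c\min(\tau^2,n\eps^3)$, then $\Adv_k\le C/\tau$ with high probability.
\item[(b)] If $\eps\ge0$, $m\ge n^{5/6+\delta}$, and $k\le n^{\delta/2}$, then $\Adv_k\le Cn^{-3\delta/5}$ with high probability.
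\end{enumerate}
\end{theorem}

For fixed $\lambda<\lambda_c$, part (a) rules out degree $cm^2/n$. Up to logarithmic factors, this is the exponent in the running time of \cite{DKWB}.

\subsection{Phase Diagram and Comparison with Kernel PCA}\label{sec:cons}

\begin{corollary}\label{cor:phase}
Fix $\delta>0$. Suppose $\lambda\le\lambda_c$ and that $\theta$ is bounded away from zero.
\begin{enumerate}
\item Let $\beta_0\sqrt n\le m\le n^{5/6-\delta}$. If $\tau\le c_0$, exact recovery is possible in time $O(n^3)$. If $\tau\to\infty$, then $\Adv_{c\tau^2}\to0$ in probability.
\item Let $n^{5/6+\delta}\le m\le p/4$. Then $\Adv_{n^{\delta/2}}\to0$ in probability, whatever the value of $\tau$.
\end{enumerate}
\end{corollary}

Generalized covariance thresholding \cite{FMR} applies an odd kernel $f$ to the off-diagonal entries of $\sqrt n\,Y$ and takes the leading eigenvector. The formulas of \cite{FMR} yield a bound that holds for all kernels at once.

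\begin{proposition}\label{prop:gct}
Let $\lambda$ and $\beta$ be fixed. If generalized covariance thresholding with a kernel covered by \cite[Theorem 2.4]{FMR} is informative, then $\beta^2\sinh(\theta^2/\beta^2)>\gamma$. In particular, $\eps\le C\beta^{-4}$.
\end{proposition}

Hence, for all large fixed $\beta$, the spectral cascade succeeds at signal strengths where every such kernel fails.

\begin{remark}
We have not optimized $c_0$. Theorem \ref{thm:low} suggests that $\exp(\widetilde\Theta(\tau^2))$ is the true complexity when $\tau$ is large and $m\ll n^{5/6}$, but we have not proved an algorithm with this running time.
\end{remark}

\section{Principal Components Near the Edge}\label{sec:edge}

This section describes how $v$ is distributed among the principal components. The likelihood of $Y$ relative to the case $\lambda=1$ is proportional to $\exp(\kappa\,v^\top Yv/2)$, where $\kappa=n\theta/\lambda$. When $\lambda=1$, the matrix $U$ is Haar distributed and independent of $\Lambda$. Therefore the law of $\Lambda$ does not depend on $v$, and given $\Lambda$, the density of $U$ with respect to Haar measure is
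\begin{equation}\label{bingham}
\pi(U^\top v),\qquad\text{where}\quad\pi(a)\propto\exp\Big(\frac\kappa2\,a^\top\Lambda a\Big).
\end{equation}
Here $\pi$ is a probability density with respect to the uniform probability measure on the unit sphere. It is the conditional density of the coefficient vector $U^\top v$.

The first estimate drives the algorithm. Let $d(\alpha)$ be the number of eigenvalues in $I(\alpha)$, and let $\nu(\alpha)$ be the squared norm of the projection of $v$ onto the span of the corresponding eigenvectors.

\begin{theorem}\label{thm:band}
There is a constant $\bar\alpha>0$ such that, for every fixed $\delta>0$, with high probability,
\[
d(\alpha)\asymp n\alpha^3\quad\text{and}\quad\nu(\alpha)\asymp\alpha\qquad\text{for all }\ \max\big(|\eps|,n^{-1/3+\delta}\big)\le\alpha\le\bar\alpha .
\]
\end{theorem}

The second estimate drives the lower bound. Given $\Lambda$, let $a$ and $a'$ be independent with density $\pi$, and write $M_j=\E[\ip{a,a'}^j\mid\Lambda]$.

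\begin{theorem}\label{thm:post}
Fix $\delta\in(0,1/3)$. The following hold with high probability.
\begin{enumerate}
\item[(a)] If $\eps\ge n^{-1/3+\delta}$, then $M_j\le(Cj/(n\eps))^{j/2}$ for all even $j\le n\eps^3$.
\item[(b)] If $\eps\ge0$, then $M_j\le(Cn^{-1/3+\delta})^j$ for all even $j\le n^{3\delta}$.
\end{enumerate}
\end{theorem}

Both theorems are proved in Appendix \ref{app:A}.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:alg}}

Throughout, $\sqrt n\le m\le n^{5/6-\delta}$, $|\eps|\le\alpha_0$, and $n$ is large. We assume that $\alpha_0$ is below a small constant. The same is then true of $\alpha_T\le2\max(\alpha_0,(m/p)^{3/4})$. The constants in the lemmas do not depend on $c_0$ or $\beta_0$, which are chosen at the end.

Write $a_t=Q_t^\top v$. Since $\alpha_0\ge c_0n^{-1/3+\delta}$, Theorem \ref{thm:band} shows that with high probability
\begin{equation}\label{bands}
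d_t\asymp n\alpha_t^3\ge n^{\delta},\qquad\|a_t\|^2\asymp\alpha_t,\qquad0\le t\le T .
\end{equation}
We condition on $(\Lambda,U^\top v)$ and assume (\ref{bands}). Let $\cF_t$ be generated by $\Lambda$, $U^\top v$, and $Q_0,\dots,Q_{t-1}$. For weights $b\in[-1,1]^p$, define
\[
\bar b=\frac1p\sum_{i=1}^pb_i,\qquad\Delta(b)=\frac1m\sum_{i\in\cS}b_i-\bar b=\Big(1-\frac mp\Big)\Big(\frac1m\sum_{i\in\cS}b_i-\frac1{p-m}\sum_{i\notin\cS}b_i\Big).
\]

\begin{lemma}\label{lem:cond}
Let $\Pi$ project onto the span of $Q_0,\dots,Q_{t-1}$, and let $W$ be the orthogonal complement of that span and $v$. Put $r=\|v-\Pi v\|$, $\tilde v=(v-\Pi v)/r$, and $\tilde a=a_t/r$. Then
\begin{equation}\label{rep}
Q_t=\tilde v\,\tilde a^\top+VR,\qquad R=(I-\tilde a\tilde a^\top)^{1/2},
\end{equation}
where, given $\cF_t$, the matrix $V$ is a uniformly random orthonormal $d_t$-frame in $W$.
\end{lemma}

\begin{proof}
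The columns of $Q_t$ are orthogonal to the range of $\Pi$, and $Q_t^\top\tilde v=\tilde a$. Hence their projections onto $W$ have Gram matrix $R^2$, which gives (\ref{rep}) for some frame $V$. By (\ref{bingham}), the law of $U$ is invariant under left multiplication by orthogonal matrices fixing $v$. Those that act trivially on $W^\perp$ preserve the conditioning and act transitively on the frames of $W$.
\end{proof}

\begin{lemma}\label{lem:lev}
There are constants $c_1,c_2>0$ such that, if $1/(\beta\sqrt{\alpha_0})\le c_1$, then with high probability $\Delta(b_0)\ge c_2/(\beta\sqrt{\alpha_0})$.
\end{lemma}

\begin{proof}
Drop the index $0$. Put $\sigma=2\sqrt d$, $A=p\|a\|^2/m$, and $\ell_i=p\|Q^\top e_i\|^2$. By (\ref{bands}),
\[
\frac A\sigma\asymp\frac1{\beta\sqrt\alpha},\qquad\frac dm\le C\alpha^2A .
\]
Let $y$ consist of the first $d$ coordinates of a uniform vector on the sphere of radius $\sqrt p$ in $\R^{p-1}$. By Lemma \ref{lem:cond}, $\sqrt p\,Q^\top e_i$ has the law of $\sqrt p\,v_ia+\sqrt{1-v_i^2}\,Ry$. Therefore $\ell_i-d$ has the law of $X=\|Ry\|^2-d$ if $i\notin\cS$, and of $X+h$ if $i\in\cS$, where
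\[
h=A+\xi-\frac{\|Ry\|^2}m,\qquad\xi=2\sqrt{p/m}\,\sqrt{1-1/m}\ \ip{a,Ry}.
\]
The variable $\|y\|^2/p$ is Beta distributed, so $\|y\|^2$ has mean $d+O(1)$ and variance at most $2d$. Since $\|Ry\|^2=\|y\|^2-\ip{a,y}^2$, we get $\E X^2\le4d$, and thus $\E\cos(X/\sigma)\ge1/2$. Moreover, $\xi$ is odd in $y$ while $X$ is even, and $\E h^2\le C(A^2+A)$. Taylor's theorem gives
\[
\E\sin\frac{X+h}\sigma-\E\sin\frac X\sigma\ge\frac{\E[h\cos(X/\sigma)]}\sigma-\frac{\E h^2}{2\sigma^2}\ge\frac A\sigma\Big(\frac12-C\alpha^2-C\frac{A+1}\sigma\Big)\ge\frac A{4\sigma}.
\]
Hence $\E\Delta(b)\ge c/(\beta\sqrt\alpha)$.

For the variance, write $\Delta(b)=\sum_i\omega_ib_i$, where $\sum_i\omega_i^2\le1/m$. The gradient of $b_i$ with respect to $V$ is supported on row $i$ and has norm at most $2\sqrt{p\ell_i}/\sigma$. Since $\E\ell_i\le C(d+A)\le Cd$, the expected squared Frobenius norm of the gradient of $\Delta(b)$ is at most $Cp/m$. The Poincar\'e inequality on $SO(p-1)$ has constant $C/p$ \cite{Mec}, so $\mathrm{Var}\,\Delta(b)\le C/m$. By Chebyshev's inequality, $\Delta(b)$ is below half its mean with probability at most $C\beta^2\alpha/m=C\alpha m/n=o(1)$.
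\end{proof}

\begin{lemma}\label{lem:step}
There is a constant $C_1$ with the following property. Let $1\le t\le T$, and suppose $\Delta(b_{t-1})\ge C_1\sqrt{\alpha_t}$. Then, with probability at least $1-Ce^{-cd_t}$ given $\cF_t$:
\begin{enumerate}
\item if $t<T$, then $\Delta(b_t)\ge c\min(1,\alpha_tp/m)$;
\item if $t=T$, then $|\cJ\cap\cS|\ge3m/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\alpha,d,a,Q,y,w$ for the objects with index $t$. Put $b=b_{t-1}$ and $B=\diag(b)$, which are $\cF_t$-measurable. Summing (\ref{bands}) over the earlier bands shows that $W$ has codimension at most $Cn\alpha^3$ and that $1-r^2\le C\alpha$. Consequently,
\begin{equation}\label{small}
\|\tilde v-v\|\le C\sqrt\alpha,\qquad\|\tilde a-a\|\le C\alpha^{3/2},\qquad\|R-I\|\le C\alpha .
\end{equation}
We may realize $V=P_WG(G^\top P_WG)^{-1/2}$, where $P_W$ projects onto $W$ and $G\in\R^{p\times d}$ is standard Gaussian and independent of $\cF_t$. With probability at least $1-Ce^{-cd}$,
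\begin{equation}\label{gauss}
\begin{gathered}
\|V-G/\sqrt p\|\le C\alpha^{3/2},\qquad\|p^{-1}G^\top BG-\bar bI\|\le C\alpha^{3/2},\\
\|G^\top B\tilde v\|\le C\sqrt d,\qquad\|G_\cS\|\le C(\sqrt m+\sqrt d),
\end{gathered}
\end{equation}
where $G_\cS$ contains the rows indexed by $\cS$. The first bound holds because $\|G-P_WG\|\le C\sqrt{n\alpha^3}$ and the singular values of $P_WG$ are $\sqrt p+O(\sqrt{n\alpha^3})$. The second follows from Bernstein's inequality and a net of the sphere in $\R^d$.

\emph{The leading eigenvector.} By (\ref{gauss}), both $\|V^\top BV-\bar bI\|$ and $\|V^\top B\tilde v\|$ are $O(\alpha^{3/2})$. Inserting (\ref{rep}) and using $R^2=I-\tilde a\tilde a^\top$,
\[
Q^\top BQ=\bar bI+(\tilde v^\top B\tilde v-\bar b)\,\tilde a\tilde a^\top+O(\alpha^{3/2})=\bar bI+\Delta(b)\,aa^\top+O(\alpha^{3/2}).
\]
The last step uses (\ref{small}), $\|a\|^2\le C\alpha$, and $v^\top Bv-\bar b=\Delta(b)$. If $C_1$ is large, the error has norm at most $\Delta(b)\|a\|^2/4$. Comparing the Rayleigh quotients of $y$ and $a$ then gives
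\begin{equation}\label{overlap}
\ip{a,y}^2\ge\|a\|^2/2\ge c\alpha .
\end{equation}
In addition, (\ref{rep}), (\ref{small}), and (\ref{gauss}) imply
\begin{equation}\label{wrep}
w=\ip{a,y}v+Gy/\sqrt p+e,\qquad\|e\|\le C\alpha .
\end{equation}

\emph{The case $t<T$.} Let $g_i=\sqrt p\,v_ia+G^\top e_i$. For $\mathcal A\in\{\cS,\cS^c\}$, consider
\[
D_{\mathcal A}=\sup_{\|x\|=1}\ \bigg|\frac1{|\mathcal A|}\sum_{i\in\mathcal A}\Big(\phi(\ip{g_i,x})-\E\phi(\ip{g_i,x})\Big)\bigg| .
\]
The function $\phi$ is $1$-Lipschitz and vanishes at zero. By symmetrization and contraction,
\[
\E D_{\mathcal A}\le4\sqrt{(d+p\|a\|^2/m)/m}\le C\alpha\sqrt{p/m},
\]
where we used $\alpha\ge1/m$. As $D_{\mathcal A}$ is $m^{-1/2}$-Lipschitz in $G$, the same bound holds for $D_{\mathcal A}$ itself with probability $1-e^{-d}$, after enlarging $C$. The vector $e$ in (\ref{wrep}) also changes the average of $b_t$ over $\mathcal A$ by at most $C\alpha\sqrt{p/m}$.

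For a standard Gaussian $g$, we have $\E\phi(\mu+g)=1-e^{-\mu^2/4}/\sqrt2$. With $\mu^2=p\ip{a,y}^2/m\ge c\alpha p/m$, we obtain
\[
\Delta(b_t)\ge\Big(1-\frac mp\Big)\frac{1-e^{-\mu^2/4}}{\sqrt2}-C\alpha\sqrt{p/m}.
\]
Since $\alpha<(m/p)^{3/4}$ and $m/p\to0$, the last term is $o(\min(1,\alpha p/m))$. This proves the first claim.

\emph{The case $t=T$.} Now $\sqrt{m/p}\le\alpha^{2/3}$. By (\ref{gauss}), (\ref{overlap}), and (\ref{wrep}),
\[
\|w_\cS-\ip{a,y}v_\cS\|\le C\alpha^{2/3}\le|\ip{a,y}|/4 .
\]
Hence at least $3m/4$ indices $i\in\cS$ satisfy
\[
w_i^2\ge\frac{\ip{a,y}^2}{4m}\ge\frac cp\Big(\frac pm\Big)^{1/4}>\frac1N .
\]
As $w$ is a unit vector, all of them belong to $\cJ$.
\end{proof}

\begin{lemma}\label{lem:round}
With high probability, Step 3 returns $\pm v$ simultaneously for all sets $\cJ$ of size $N$ with $|\cJ\cap\cS|\ge3m/4$.
\end{lemma}

\begin{proof}
Let $E=Y-\Sigma$. By union bounds, with high probability,
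\[
\max_{|\mathcal A|\le3N}\|E_{\mathcal A\mathcal A}\|\le C\sqrt{\frac{N\log p}n}=o(1),\qquad\sqrt m\,\|Ev\|_\infty\le C\sqrt{\frac{m\log p}n}=o(1).
\]
Then $Y_{\cJ\cJ}=I+\theta v_\cJ v_\cJ^\top+o(1)$ with $\|v_\cJ\|^2\ge3/4$. After replacing $v$ by $-v$ if necessary, $\ip{x_0,v}\ge1/2$.

Put $h_k=x_k-v$, so that $\|h_0\|\le1$, and suppose $\|h_k\|\le1$. Optimality of $x_{k+1}$ gives $\ip{(Y-I)x_k,h_{k+1}}\ge0$, that is,
\[
\frac\theta2\ip{v,x_k}\|h_{k+1}\|^2\le\ip{Ev,h_{k+1}}+\ip{Eh_k,h_{k+1}}.
\]
The entries of $h_{k+1}$ are integer multiples of $m^{-1/2}$, so $\|h_{k+1}\|_1\le\sqrt m\,\|h_{k+1}\|^2$. The vectors $h_k$ and $h_{k+1}$ are jointly supported on at most $3N$ coordinates. The right-hand side is therefore $o(1)\|h_{k+1}\|(\|h_{k+1}\|+\|h_k\|)$. Since $\ip{v,x_k}\ge1/2$, it follows that $\|h_{k+1}\|\le\|h_k\|/2$. The final error is at most $1/n<m^{-1/2}$, so it is zero.
\end{proof}

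\begin{proof}[Proof of Theorem \ref{thm:alg}]
Take $c_0=c_2/(\sqrt2\,C_1)$. Choose $\beta_0\ge1$ so large that $c_0/\beta_0$ is below the small constant required above and $(c_0\beta_0)^{-1/2}\le c_1$. Lemma \ref{lem:lev} gives
\[
\Delta(b_0)\ge\frac{c_2}{c_0}\sqrt{\alpha_0}=C_1\sqrt{\alpha_1}.
\]
For $1\le t<T$, we have $\alpha_t\le(m/p)^{3/4}\to0$ and
\[
\sqrt{\alpha_t}\,\frac pm\ge\sqrt{c_0}\ \frac{n^{1/4}p}{m^{3/2}}\ge\sqrt{c_0}\,\gamma\,n^{3\delta/2}\to\infty .
\]
Thus the conclusion of Lemma \ref{lem:step} at step $t$ implies its hypothesis at step $t+1$. There are $O(\log n)$ steps, each failing with probability at most $Ce^{-cn^\delta}$. Hence $|\cJ\cap\cS|\ge3m/4$ with high probability, and Lemma \ref{lem:round} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:low}}

Let $\cH$ denote the orthogonal projection of symmetric $j$-tensors onto the traceless ones. The following lemma, proved in Appendix \ref{app:B}, measures how far the sparse prior is from being spherical.

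\begin{lemma}\label{lem:prior}
Let $v$ be uniform on $\cV$ and $m\le p/4$. For $1\le j\le m^2/(8^4p)$,
\[
\|\cH\,\E v^{\otimes j}\|^2\le\Big(\frac{Cj^3}{pm^2}\Big)^{j/4}.
\]
The left-hand side vanishes if $j$ is odd or $j=2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Fix $\Lambda$. By (\ref{bingham}), $U$ is Haar distributed under $\Q$ and has density $L(U)=\E_v\,\pi(U^\top v)$ under $\P$. Expand $\pi=\sum_j\pi_j$ in spherical harmonics, and set $L_j(U)=\E_v\,\pi_j(U^\top v)$, so that $L_0=1$.

The function $L_j$ is a matrix coefficient of the irreducible representation of $O(p)$ on harmonics of degree $j$. This representation does not occur in $(\R^p)^{\otimes i}$ for $i<j$, because a planar rotation acts on $(x_1+\ii x_2)^j$ with frequency $j$ and on the tensor power with frequencies at most $i$. By Schur orthogonality, the $L_j$ are mutually orthogonal, and $L_j$ is orthogonal to all polynomials in $U$ of degree less than $j$. Cauchy--Schwarz now yields
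\begin{equation}\label{adv}
\Adv_k^2\le\sum_{j=1}^k\E_\Q L_j^2 .
\end{equation}

Let $N_j$ be the dimension of the harmonics of degree $j$, and let $P_j$ be the Gegenbauer polynomial normalized by $P_j(1)=1$. The addition formula and Schur orthogonality give \cite{DX}
\[
\E_\Q L_j^2=\|\pi_j\|_{L^2}^2\,\E P_j(\ip{v,v'}),\qquad\|\pi_j\|_{L^2}^2=N_j\,\E P_j(\ip{a,a'}),
\]
where $v,v'$ are independent and uniform on $\cV$, and $a,a'$ are independent with density $\pi$. For unit vectors $x$ and $y$,
\[
P_j(\ip{x,y})=\ell_j\ip{\cH x^{\otimes j},\cH y^{\otimes j}},\qquad\ell_j=\prod_{i=0}^{j-1}\frac{p+2i-2}{p+i-2}\le2^j ,
\]
where $\ell_j$ is the leading coefficient of $P_j$. Also $N_j\le(2ep/j)^j$ for $j\le p$, and $\|\cH\,\E a^{\otimes j}\|^2\le\|\E a^{\otimes j}\|^2=M_j$. Lemma \ref{lem:prior} applies to all $j\le k$ in both parts of the theorem. Only even $j\ge4$ contribute to (\ref{adv}), and for these
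\begin{equation}\label{Lj}
\E_\Q L_j^2\le\Big(\frac{Cn^3}{jm^2}\Big)^{j/4}M_j .
\end{equation}

In part (a), Theorem \ref{thm:post}(a) bounds (\ref{Lj}) by $(Cj/\tau^2)^{j/4}$. If $c$ is small, the sum of these terms over $4\le j\le c\tau^2$ is at most $C/\tau^2$.

In part (b), apply Theorem \ref{thm:post}(b) with $\delta/5$ in place of $\delta$. Then (\ref{Lj}) is at most $(Cn^{5/3+4\delta/5}/m^2)^{j/4}\le(Cn^{-6\delta/5})^{j/4}$, and the sum over $j\ge4$ is at most $Cn^{-6\delta/5}$.
\end{proof}

\subsection{Proofs for Section \ref{sec:cons}}

\begin{proof}[Proof of Corollary \ref{cor:phase}]
If $m\le n^{5/6-\delta}$ and $\tau\ge1$, then $\eps\ge n^{-1/3+\delta}\ge(m/n)^2$, and so $\tau^2\le n\eps^3$. Both claims now follow from Theorems \ref{thm:alg} and \ref{thm:low}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gct}]
Let $f_\ell$ be the Hermite coefficients of the kernel, scaled so that $f_1=1$. Put
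\[
b^2=\sum_{\ell\ge3}f_\ell^2,\qquad t=\sum_{\ell\ge3}\frac{f_\ell\,\theta^\ell}{\sqrt{\ell!}\,\beta^{\ell-1}},\qquad\rho^2=\beta^2\sinh(\theta^2/\beta^2)-\theta^2 .
\]
Only odd $\ell$ occur, so $|t|\le b\rho$ by Cauchy--Schwarz. According to \cite[Theorem 2.4]{FMR}, the method is informative if and only if the root $x\in(-1/\gamma,0)$ of $(1+\gamma x)(1+tx)+\theta x=0$ satisfies $x^{-2}>\gamma(1+\gamma x)^{-2}+\gamma b^2$.

With $y=-x/(1+\gamma x)$, these conditions read $1=\theta y+t|x|$ and $y^2+b^2x^2<1/\gamma$. Hence
\[
1\le\theta y+\rho b|x|<\sqrt{(\theta^2+\rho^2)/\gamma},
\]
which is the first claim. For $\beta\ge1$ and $\theta\le\sqrt\gamma$ we have $\rho^2\le C\beta^{-4}$, which gives the second. For $\beta<1$ the second claim is trivial.
\end{proof}

\appendix

\section{Proof of Theorems \ref{thm:band} and \ref{thm:post}}\label{app:A}

Define
\[
g(z)=v^\top(S-z)^{-1}v,\qquad s_Y(z)=p^{-1}\mathrm{tr}(Y-z)^{-1},\qquad s_v(z)=v^\top(Y-z)^{-1}v .
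\]
The matrix $Z\Sigma Z^\top$ is a rank-one perturbation of $ZZ^\top$, so the eigenvalues of $Y$ and $S$ interlace. The normalized traces of their resolvents therefore differ by at most $C/(n\,\Im z)$. Also $\Im s(z)\le C|z-\lambda_+|^{1/2}$ by (\ref{mp}). Theorem \ref{thm:local} with $\omega=\delta/2$ now shows that, with high probability,
\begin{equation}\label{ll}
|g(z)-s(z)|+|s_Y(z)-s(z)|=o\big(|z-\lambda_+|^{1/2}\big)
\end{equation}
uniformly over $|z-\lambda_+|\le1/2$ and $\Im z\ge n^{-2/3+\delta}$. We work on this event.

\begin{proof}[Proof of Theorem \ref{thm:band}]
Since $Y-z=\Sigma^{1/2}\big(S-z+(z\theta/\lambda)vv^\top\big)\Sigma^{1/2}$, the Sherman--Morrison formula gives
\[
1/s_v(z)=\lambda/g(z)+\theta z .
\]
Let $z=E+\ii\eta$ with $E\in I(\alpha)$ and $n^{-2/3+\delta}\le\eta\le\alpha^2$. If $\bar\alpha$ is small, then $\sqrt{z-\lambda_+}\sqrt{z-\lambda_-}$ has modulus $\asymp\alpha$ and argument in $[\pi/4,5\pi/8]$. By (\ref{mp}) and (\ref{ll}), $\Im s_Y(z)\asymp\alpha$ and
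\[
\frac1{s_v(z)}=-(1+\sqrt\gamma)\eps-\frac\lambda2\sqrt{z-\lambda_+}\sqrt{z-\lambda_-}+O(\alpha^2)+o(\alpha).
\]
As $|\eps|\le\alpha$, this has modulus at most $C\alpha$ and imaginary part at most $-c\alpha$. Thus $\Im s_v(z)\asymp1/\alpha$. The constants do not depend on $\eta$.

It remains to show the following. If the Stieltjes transform $s_\mu$ of a measure $\mu$ satisfies $\Im s_\mu\asymp H$ on this range of $z$, then $\mu(I(\alpha))\asymp\alpha^2H$. Let $E_0=\lambda_+-2\alpha^2$ and $z_0=E_0+\ii\alpha^2$. The upper bound is $\mu(I(\alpha))\le2\alpha^2\,\Im s_\mu(z_0)$. For the lower bound, note that for every real $x$,
\[
\int_{|E-E_0|\le\alpha^2/2}\frac{\eta\,dE}{(x-E)^2+\eta^2}\le\pi\,\mathbf 1_{x\in I(\alpha)}+8\eta\,\frac{\alpha^2}{(x-E_0)^2+\alpha^4}.
\]
Integrating against $\mu$ gives $c\alpha^2H\le\pi\mu(I(\alpha))+C\eta H$. Take $\eta$ to be a small constant multiple of $\alpha^2$.
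\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:post}]
Let $u\le1/2$ be at least a constant multiple of $n^{-1/3+\delta}$, and put $z=\lambda_++u^2$. By Theorem \ref{thm:edge}, with high probability $u^2/2\le z-\lambda_1\le z-\lambda_2\le2u^2$. Set $D_i=\kappa(z-\lambda_i)$, and let $\zeta_i\sim\mathcal N(0,1/D_i)$ be independent. Then $\pi$ is the law of $\zeta$ conditioned on $\|\zeta\|=1$.

\emph{Comparison with the Gaussian vector.} Let $f$ be the density of $\|\zeta\|^2$, and let $K=\sup_{x\le1}f(x)/f(1)$. Biasing a $\chi^2_1$ variable by its $\ell$-th power produces a $\chi^2_{1+2\ell}$ variable. Therefore, for every multi-index $\ell$,
\[
\E a^{2\ell}=\E\zeta^{2\ell}\cdot\frac{\E f(1-X_\ell)}{f(1)}\le K\,\E\zeta^{2\ell},
\]
where $X_\ell\ge0$ is a sum of independent variables $\chi^2_{2\ell_i}/D_i$. All other monomials have mean zero under both laws. Expanding $\ip{a,a'}^j$ in monomials and using Bernstein's inequality, we get for even $j$ and an independent copy $\zeta'$ of $\zeta$
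\begin{equation}\label{Mj}
M_j\le K^2\,\E\ip{\zeta,\zeta'}^j\le K^2C^j\big(\sqrt j\,\sigma+j/D_1\big)^j,\qquad\sigma^2=\sum_iD_i^{-2}.
\end{equation}

\emph{Estimates on the $D_i$.} By (\ref{mp}) and (\ref{ll}), $s_Y(z+\ii u^2)=s(\lambda_+)+O(u)$. Since $z-\lambda_i\ge u^2/2$,
\[
\frac1p\sum_i\frac1{z-\lambda_i}\ge-\mathrm{Re}\,s_Y(z+\ii u^2),\qquad\frac1p\sum_i\frac1{(z-\lambda_i)^2}\le\frac{5\,\Im s_Y(z+\ii u^2)}{u^2}.
\]
A direct calculation gives $p|s(\lambda_+)|/\kappa=1+\eps/(\theta\lambda_c)$. It follows that
\begin{equation}\label{Dest}
\sum_iD_i^{-1}\ge1+c\eps-Cu,\qquad\sigma^2\le\frac C{nu}=o(u^2),\qquad D_1\asymp D_2\asymp nu^2 .
\end{equation}

\emph{The constant $K$.} A sum of independent Gamma variables is self-decomposable, and hence unimodal \cite{Yam}. A mode of a unimodal law lies within $\sqrt3$ standard deviations of its mean \cite{JR}. By (\ref{Dest}), $f$ is therefore non-decreasing on $(-\infty,x_*]$, where $x_*=1+c\eps-Cu$.

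In part (a), take $u$ to be a small constant multiple of $\eps$, so that $x_*\ge1$ and $K=1$. For $j\le n\eps^3$ we have $j/(n\eps^2)\le\sqrt{j/(n\eps)}$, and the claim follows from (\ref{Mj}) and (\ref{Dest}).

In part (b), take $u=n^{-1/3+\delta}$, so that $x_*\ge1-Cu$. For $x>0$, the density of $\zeta_1^2+\zeta_2^2$ multiplied by $e^{D_2x/2}$ is proportional to
\[
\int_0^1\frac{e^{(D_2-D_1)xt/2}}{\sqrt{t(1-t)}}\,dt,
\]
which is non-decreasing in $x$. Convolution with a positive measure preserves this property, so $f(x)e^{D_2x/2}$ is non-decreasing. Hence $K\le e^{CD_2u}\le e^{Cnu^3}$. Let $J$ be the largest even integer not exceeding $nu^3=n^{3\delta}$. Then (\ref{Mj}) gives $M_J\le(Cu)^J$, and Jensen's inequality extends the bound to all even $j\le J$.
\end{proof}

\section{Proof of Lemma \ref{lem:prior}}\label{app:B}

Odd moments of $v$ vanish and $\E vv^\top=I_p/p$, which gives the last claim. Now let $j$ be even. Identify a symmetric $j$-tensor $T$, possibly complex, with the polynomial $\ip{T,x^{\otimes j}}/j!$. If this polynomial is $\sum_\ell T_\ell x^\ell/\ell!$, then $\|T\|^2=j!\sum_\ell|T_\ell|^2/\ell!$. The projection $\cH$ annihilates every tensor whose polynomial is divisible by $\|x\|^2$.

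\emph{Reduction to independent coordinates.} For $\varrho\in\mathbb C$, let $T^\varrho$ be the tensor given by the degree-$j$ part of
\[
\prod_{i=1}^p\Big(1+\varrho\big(\cosh(x_i/\sqrt m)-1\big)\Big).
\]
An entry of $T^\varrho$ equals $m^{-j/2}\varrho^r$ if it has $r$ distinct indices, each repeated an even number of times. All other entries vanish. The tensor $\E v^{\otimes j}$ has the same form, with $\binom{p-r}{m-r}/\binom pm$ in place of $\varrho^r$.

Let $z=\frac m{p-m}e^{\ii\varphi}$, $\varrho=z/(1+z)$, and $w(\varphi)=(1+z)^pz^{-m}/\binom pm$. By Cauchy's formula,
\[
\E v^{\otimes j}=\frac1{2\pi}\int_{-\pi}^\pi T^{\varrho}\,w(\varphi)\,d\varphi .
\]
Here $|\varrho|\le2m/p\le1/2$. With $q=m/p$,
\[
|w(\varphi)|=\frac{|1-q+qe^{\ii\varphi}|^p}{\binom pmq^m(1-q)^{p-m}}\le C\sqrt m\,e^{-cm\varphi^2},
\]
so $\int|w|\le C$. It suffices to bound $\|\cH T^\varrho\|$ for each $|\varrho|\le2m/p$.

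\emph{Removing the quadratic term.} Multiplying the generating function by $e^{-\varrho\|x\|^2/(2m)}$ changes its degree-$j$ part by a multiple of $\|x\|^2$. The product becomes $\prod_i\psi(x_i/\sqrt m)$, where
\[
\psi(y)=e^{-\varrho y^2/2}\big(1+\varrho(\cosh y-1)\big)=1+\sum_{\ell\ge2}\psi_\ell\,\frac{y^{2\ell}}{(2\ell)!}.
\]
Every term in the expansion of $\psi_\ell$ contains a factor $\varrho$, so
\[
|\psi_\ell|\le|\varrho|\sum_{i=0}^\ell\binom{2\ell}{2i}(2i-1)!!\le|\varrho|\,4^\ell\sqrt{(2\ell)!}\,.
\]
Consequently, $\|\cH T^\varrho\|^2/j!$ is at most the coefficient of $t^j$ in
\[
\Big(1+|\varrho|^2\sum_{\ell\ge2}(4t/m)^{2\ell}\Big)^p .
\]
This series has non-negative coefficients, and for $0<t\le m/8$ it is at most $\exp(Ct^4/(pm^2))$. The choice $t=(jpm^2)^{1/4}$ is admissible because $j\le m^2/(8^4p)$. It gives
\[
\|\cH T^\varrho\|^2\le j!\,e^{Cj}(jpm^2)^{-j/4}\le\Big(\frac{Cj^3}{pm^2}\Big)^{j/4},
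\]
as required. \qed

\end{document}
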